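\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{que}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\ba}{\mathbf a}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bt}{\mathbf t}
\newcommand{\bff}{\mathbf f}
\newcommand{\Ve}{V_{\rm erg}}
\newcommand{\Vi}{V_{\rm inv}}
\newcommand{\Vp}{V_{\rm path}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Topological pressure with variable weights]{Variational principle for topological pressure with variable weights}
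\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_1,\ldots,\pi_k$ be factor maps of a topological dynamical system $(X,T)$, and let $u_1,\ldots,u_k$ be positive continuous functions on $X$. We define a pressure in which the $i$-th factor is observed until the Birkhoff sum of $u_i$ reaches a common level. Constant weights give the weighted pressure of Feng and Huang. Under specification and finite entropy, we prove that their variational principle holds for all potentials if and only if the vectors $(\int u_i\,d\mu)_{i=1}^k$, with $\mu$ invariant, span a space of dimension at most two. For arbitrary weights we prove a variational principle over paths of invariant measures. This answers the question of Feng and Huang on Gatzouras--Lalley carpets. We also treat the corresponding problem for Hausdorff dimension on surfaces. The variational principle holds for every mixing dominated $C^1$ repeller, and it fails for some planar repellers of any prescribed finite smoothness.
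\end{abstract}

\maketitle

\section{Introduction}

Motivated by the dimension theory of Bedford--McMullen carpets and by the work of Kenyon and Peres \cite{KP}, Feng and Huang \cite{FH} extended the Ruelle--Walters variational principle to towers of factor maps. By a \emph{topological dynamical system} (TDS) we mean a continuous self-map $T$ of a compact metric space $(X,d)$. We write $\M(X,T)$ and $\E(X,T)$ for its invariant and its ergodic probability measures. Let $(X_1,T_1)\to\cdots\to(X_k,T_k)$ be a tower of factor maps, let $a_1>0$, $a_2,\ldots,a_k\ge0$ and $f\in C(X_1)$. The main result of \cite{FH} states that the $\ba$-weighted pressure satisfies
\begin{equation}\label{e-FH}
P^\ba(T_1,f)=\sup_{\mu\in\M(X_1,T_1)}\Big\{\sum_{i=1}^k a_ih_{\mu_i}(T_i)+\int f\,d\mu\Big\},
\end{equation}
where $\mu_i$ is the image of $\mu$ on $X_i$.

The constants $a_i$ encode expansion rates which are the same at every point. In the carpets of Lalley and Gatzouras \cite{LG} the rates vary, and the dimension formula involves ratios of entropies to Lyapunov exponents. This led Feng and Huang to the following problem \cite[Section 7.3]{FH}.

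\begin{que}\label{que}
Does the dimension formula for Gatzouras--Lalley carpets have a topological extension analogous to \eqref{e-FH}?
\end{que}

Since then, Tsukamoto \cite{Ts} and Alibabaei \cite{Al} have found another definition of $P^\ba$, and local, relative and amenable versions of \eqref{e-FH} have been proved \cite{Cai,Yin,YCYY}. In all these works the weights are constant. Variable rates have been studied for particular geometric models. In the plane, the Hausdorff dimension is the supremum of the dimensions of ergodic measures for the carpets of \cite{LG} and \cite{Ba}, and for certain nonlinear products and skew products \cite{GP,Lu}. Das and Simmons \cite{DS} showed that this fails for self-affine sponges in $\R^3$, and computed the dimension of such sponges by means of non-stationary product measures; see also Barral and Brunet \cite{BB}.

In this paper we extend \eqref{e-FH} to variable weights and determine the weights for which it remains true. Let $\pi_i:(X,T)\to(X_i,T_i)$, $1\le i\le k$, be factor maps, and let $d_i$ be the metric of $X_i$. The factors need not form a tower. Let $\bu=(u_1,\ldots,u_k)$ and $\bff=(f_1,\ldots,f_k)$ consist of continuous functions on $X$, with $u_i>0$. Write $S_ng=\sum_{j<n}g\circ T^j$ and $\mu(g)=\int g\,d\mu$.

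\begin{de}
For $x\in X$ and $r,\epsilon>0$, put
$$n_i(x,r)=\min\{n: S_nu_i(x)\ge r\},\qquad \Sigma_r\bff(x)=\sum_{i=1}^kS_{n_i(x,r)}f_i(x).$$
The \emph{$\bu$-weighted Bowen ball} $B^\bu_r(x,\epsilon)$ is the set of $y\in X$ such that
$$d_i(\pi_iT^jx,\pi_iT^jy)<\epsilon\quad\text{for }1\le i\le k,\ 0\le j<n_i(x,r).$$
Let $\cT_{r,\epsilon}$ be the family of non-empty Borel sets $A$ with $A\subseteq B^\bu_r(x,\epsilon)$ for every $x\in A$.
\end{de}

For $Z\subseteq X$ and $s\in\R$, set
$$\Lambda^s_{N,\epsilon}(Z)=\inf\sum_j\exp\Big(-sr_j+\sup_{A_j}\Sigma_{r_j}\bff\Big),$$
the infimum being over countable covers of $Z$ by sets $A_j\in\cT_{r_j,\epsilon}$ with $r_j\ge N$.

\begin{de}
The \emph{$\bu$-weighted topological pressure} of $\bff$ on $Z$ is
$$P^\bu(T,\bff,Z)=\lim_{\epsilon\to0}\ \inf\Big\{s:\lim_{N\to\infty}\Lambda^s_{N,\epsilon}(Z)=0\Big\}.$$
We write $P^\bu(T,\bff)$ when $Z=X$.
\end{de}

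For $I\subseteq\{1,\ldots,k\}$, let $h_I(\mu)$ be the entropy of the image of $\mu\in\M(X,T)$ under $(\pi_i)_{i\in I}$, with $h_\emptyset=0$. Define
$$h^\bu_\mu(T)=\int_0^\infty h_{\{i:\ t\mu(u_i)<1\}}(\mu)\,dt,\qquad F(\mu)=h^\bu_\mu(T)+\sum_{i=1}^k\frac{\mu(f_i)}{\mu(u_i)}.$$
Let $\Ve$ and $\Vi$ be the suprema of $F$ over $\E(X,T)$ and $\M(X,T)$. For example, if $k=2$, $\pi_1$ is the identity and $u_1\ge u_2$, then
\begin{equation}\label{e-GL}
h^\bu_\mu(T)=\frac{h_\mu(T)}{\mu(u_1)}+\Big(\frac1{\mu(u_2)}-\frac1{\mu(u_1)}\Big)h_{\mu\circ\pi_2^{-1}}(T_2).
\end{equation}

The \emph{rank} of $\bu$ is the dimension of the linear span of
$$\{(\mu(u_1),\ldots,\mu(u_k)):\mu\in\M(X,T)\}.$$
We say that $(X,T)$ has \emph{specification} if for each $\epsilon>0$ there is an integer $L_0\ge1$ such that, for every $L\geq 1$ and every sequence $(x_j)_{j\ge0}$ in $X$, some $y\in X$ satisfies
$$d(T^{j(L+L_0)+n}y,T^nx_j)\le\epsilon\qquad(j\ge0,\ 0\le n\le L).$$
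Mixing subshifts of finite type and mixing repellers have this property. Our main result is the following.

\begin{thm}\label{thm-main}\
\begin{itemize}
\item[(i)] If $\bu$ has rank one, then $P^\bu(T,\bff)=\Ve=\Vi$.
\item[(ii)] If $\bu$ has rank two, then $\Ve\le P^\bu(T,\bff)\le\Vi$. If moreover $(X,T)$ has specification, the three numbers are equal.
\item[(iii)] If $\bu$ has rank at least three, and $(X,T)$ has specification and finite topological entropy, then $P^\bu(T,\bff)>\Vi$ for some $\bff$.
\end{itemize}
\end{thm}

To recover \eqref{e-FH}, apply (i) to a tower with $X=X_1$, $u_i\equiv(a_1+\cdots+a_i)^{-1}$ and $\bff=(f/a_1,0,\ldots,0)$. Then $F(\mu)$ is the expression in braces in \eqref{e-FH}, and $B^\bu_n(x,\epsilon)$ is the ball $B^\ba_n(x,\epsilon)$ of \cite{FH}. Its non-empty Borel subsets belong to $\cT_{n,2\epsilon}$, and each member of $\cT_{r,\epsilon}$ lies in some $B^\ba_{\lfloor r\rfloor}(x,\epsilon)$. Hence the two pressures agree.

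Parts (i) and (ii) cover all weights when $k=2$, and they answer Question \ref{que} (see Section \ref{s-GL}). Without specification, either inequality in (ii) can be strict, and the pressure is not determined by the invariant measures (Example \ref{ex}). An equality valid for every TDS is restored by passing to Cartesian powers (Proposition \ref{pro-power}).

In higher rank, measures have to be replaced by paths. A \emph{path} is a family $\gamma=(\gamma_t)_{t\ge0}$ of measures on $X$ such that $\gamma_0=0$ and, for $t>t'$, the difference $\gamma_t-\gamma_{t'}$ is a positive measure of mass $t-t'$. It is \emph{invariant} if every $\gamma_t$ is $T$-invariant. For $r>0$, define $t_i=t_i(\gamma,r)$ by $\gamma_{t_i}(u_i)=r$. Let $\tau_1<\cdots<\tau_m$ be the distinct values of the $t_i$, and put $\tau_0=0$ and $I_j=\{i:t_i\ge\tau_j\}$. With the convention $h_I(c\mu)=ch_I(\mu)$, set
\begin{equation}\label{e-path}
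F(\gamma,r)=\frac1r\Big(\sum_{j=1}^mh_{I_j}(\gamma_{\tau_j}-\gamma_{\tau_{j-1}})+\sum_{i=1}^k\gamma_{t_i}(f_i)\Big)
\end{equation}
for invariant $\gamma$, and let $\Vp=\sup_\gamma\inf_{r>0}F(\gamma,r)$. This functional is modelled on the formula of Das and Simmons for the dimension of pseudo-Bernoulli measures on sponges. The path $\gamma_t=t\mu$ gives $F(\gamma,r)=F(\mu)$, so $\Vi\le\Vp$.

\begin{thm}\label{thm-path}
For every TDS and all $\bu$ and $\bff$, we have $\Ve\le P^\bu(T,\bff)\le\Vp$. Under specification, $P^\bu(T,\bff)=\Vp$.
\end{thm}

Theorem \ref{thm-main} suggests that two Lyapunov exponents never produce a dimension gap. A general expanding map of a surface, however, has no invariant foliation, and so no factor to which the theorem could be applied. The planar problem, with and without specification, is among the open questions of \cite{DS}.

Let $T$ be a $C^1$ map from an open subset of a Riemannian surface $M$ into $M$, and let $K\neq\emptyset$ be compact with $TK\subseteq K$. We call $K$ \emph{expanding} if $|D_xTv|>|v|$ for all $x\in K$ and $v\ne0$. It is a \emph{repeller} if, in addition, every orbit staying close enough to $K$ lies in $K$. We call $K$ \emph{dominated} if there is a continuous field of closed double cones $\cC_x\subset T_xM$, $x\in K$, each bounded by two distinct lines, with $D_xT(\cC_x\setminus\{0\})\subset\operatorname{int}\cC_{Tx}$. Put
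$$\dim_DK=\sup\{\dim_H\mu:\mu\in\E(K,T)\},$$
where $\dim_H\mu$ is the infimum of the dimensions of the Borel sets of full measure.

\begin{thm}\label{thm-dom}
If $K$ is expanding and dominated, and $(K,T)$ has specification, then $\dim_HK=\dim_DK$.
\end{thm}

\begin{thm}\label{thm-gap}
For each integer $\ell\ge1$ there is a $C^\ell$ map of $\R^2$ with a repeller $K$, topologically conjugate to a full shift, such that $\dim_HK>\dim_DK$.
\end{thm}

Thus domination cannot be omitted from Theorem \ref{thm-dom}. By Example \ref{ex}, neither can specification. The closest earlier result is due to Li, Pan, Tong and Xu \cite{LPTX}. They treat generic surface repellers, and dominated $C^{1+\alpha}$ repellers satisfying a non-integrability condition, and show that $\dim_HK$ is the zero of the sub-additive pressure by producing ergodic measures of nearly that dimension. Theorem \ref{thm-dom} does not identify the value of the dimension, but it needs neither non-integrability nor a H\"older derivative.

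Let us outline the proofs. For the upper bound in Theorem \ref{thm-path}, we rescale each orbit to a path and use compactness of the space of paths; this replaces the dynamical Frostman lemma of \cite{FH}. To deduce Theorem \ref{thm-main}, we average $F(\gamma,r)$ against $dr/r$, as Kenyon and Peres \cite{KP} do for constant weights. Variable weights create an extra term. The main point is that in rank two this term is bounded by the derivative of a bounded function. In rank three, a path which circles around a fixed measure gains an amount proportional to the enclosed area. Circular paths already underlie the example in \cite{DS}. For Theorem \ref{thm-dom}, we show that a Frostman measure of exponent greater than $\dim_DK$ satisfies an estimate on thin strips which improves itself indefinitely. For Theorem \ref{thm-gap}, we couple the two coordinates of a diagonal map by terms of high order. These terms separate some non-typical orbits more strongly than the derivative predicts.

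Section \ref{s-2} reduces the functionals to finitely many coordinates. Theorem \ref{thm-path} is proved in Sections \ref{s-3} and \ref{s-4}. Theorems \ref{thm-main}, \ref{thm-dom} and \ref{thm-gap} are proved in Sections \ref{s-5}, \ref{s-6} and \ref{s-7}. Section \ref{s-8} contains remarks, an example and questions.

\section{Reduction to finitely many coordinates}\label{s-2}

Each $h_I$ is affine, and by Jacobs' theorem \cite[Theorem 8.4]{Wa} it is the average of its values on the ergodic components. If $h_{\{1,\ldots,k\}}$ is not bounded on $\M(X,T)$, then $\Ve=\infty$. In that case Theorem \ref{thm-path} and Theorem \ref{thm-main}(i),(ii) follow from Proposition \ref{pro-erg} below. So, except in that proposition, \emph{we assume that all the $h_I$ are bounded}.

Consider the map
$$\Phi(\mu)=\big((h_I(\mu))_I,(\mu(u_i))_i,(\mu(f_i))_i\big)$$
into a finite-dimensional space with the maximum norm. We denote the coordinates of a vector $z$ by $h_I(z)$, $u_i(z)$, $f_i(z)$, and we put $\bu(z)=(u_i(z))_i$ and $g_I=h_I+\sum_{i\in I}f_i$. The closure $Q$ of $\Phi(\M(X,T))$ is compact, and it is the closed convex hull of $\Phi(\E(X,T))$.

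A \emph{$Q$-curve} is a Lipschitz curve $z(t)$, $t\geq 0$, with $z(0)=0$ and $z'(t)\in Q$ almost everywhere. For such a curve and $\bt\in(0,\infty)^k$, let
$$J(z,\bt)=\int_0^\infty g_{\{i:\ t<t_i\}}(z'(t))\,dt.$$
If $\gamma$ is an invariant path, then $z(t)=\Phi(\gamma_t)$ is a $Q$-curve and
\begin{equation}\label{e-J}
rF(\gamma,r)=J\big(z,(t_i(\gamma,r))_i\big).
\end{equation}
The integrand of $J$ is bounded, and $J(\cdot,\bt)$ is a sum of at most $k$ increments of linear functionals. Hence, for two $Q$-curves,
\begin{equation}\label{e-lip}
|J(z,\bt)-J(\tilde z,\tilde\bt)|\le C\Big(|\bt-\tilde\bt|+\sup_{t\le|\bt|}|z(t)-\tilde z(t)|\Big).
\end{equation}

Finally, for $\bw\in(0,\infty)^k$ let
$$G(z,\bw)=\int_0^\infty g_{\{i:\ \tau w_i<1\}}(z)\,d\tau.$$
This function is linear in $z$, homogeneous of degree $-1$ in $\bw$, and locally Lipschitz. If $z=\Phi(\mu)$, then $F(\mu)=G(z,\bu(z))$. Therefore
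\begin{equation}\label{e-Vi}
\Vi=\max_{z\in Q}G(z,\bu(z)).
\end{equation}

\section{The proof of Theorem \ref{thm-path}: lower bound}\label{s-3}

We use the weighted Brin--Katok theorem of Feng and Huang \cite[Theorem 4.1]{FH}: for a tower as in \eqref{e-FH} and an ergodic $\mu$ on $X_1$,
\begin{equation}\label{e-BK}
\lim_{\epsilon\to0}\liminf_{n\to\infty}\frac{-\log\mu(B^\ba_n(x,\epsilon))}{n}=\sum_ia_ih_{\mu_i}(T_i)\quad\text{for $\mu$-a.e. }x.
\end{equation}
Infinite entropy is allowed. The case $\ba=(1,0,\ldots,0)$ is the theorem of Brin and Katok \cite{BK}.

\begin{pro}\label{pro-erg}
For every TDS, $P^\bu(T,\bff)\ge\Ve$.
\end{pro}

\begin{proof}
Let $\mu$ be ergodic, and order the indices so that $\chi_i=\mu(u_i)$ is non-increasing. The images $Y_j$ of $X$ in $\prod_{i\ge j}X_i$, with the maximum metrics, form a tower. For $0<\eta<1$, define $\ba$ by $a_1+\cdots+a_j=(1-\eta)/\chi_j$. For this tower the right-hand side of \eqref{e-BK} is $(1-\eta)h^\bu_\mu(T)$.

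By Birkhoff's theorem, for almost every $x$,
$$n_i(x,r)/r\to1/\chi_i,\qquad \Sigma_r\bff(x)/r\to\sum_i\mu(f_i)/\chi_i .$$
In particular, for large $r$ the image of $B^\bu_r(x,\epsilon)$ in $Y_1$ lies in the $\ba$-weighted ball of order $\lfloor r\rfloor$ and radius $\epsilon$ about the image of $x$. Let $s<F(\mu)$. Taking $\eta$ small, we obtain $\epsilon$, $N$ and a set $Z$ of positive measure such that
$$\mu(B^\bu_r(x,\epsilon))\le\exp(-sr+\Sigma_r\bff(x))\qquad(x\in Z,\ r\ge N).$$
A member of $\cT_{r,\epsilon}$ which meets $Z$ lies in one of these balls. Thus $\Lambda^s_{N,\epsilon}(X)\ge\mu(Z)>0$, and $P^\bu(T,\bff)\ge s$.
\end{proof}

For $I\neq\emptyset$, write $d_{I,n}(x,y)=\max\{d_i(\pi_iT^jx,\pi_iT^jy):i\in I,\ 0\le j<n\}$.

\begin{pro}\label{pro-spec}
Assume specification. There is a constant $C$ such that, for every invariant path $\gamma$ and $0<\eta<1$, some compact set $X'$ with $TX'\subseteq X'$ satisfies
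$$P^\bu(T,\bff,X')\ge\inf_{r>0}F(\gamma,r)-C\eta.$$
If $\gamma_t=t\mu$, then in addition $|\nu(u_i)-\mu(u_i)|\le C\eta$ for all $i$ and all $\nu\in\M(X',T)$.
\end{pro}

\begin{proof}
In this proof $C$ denotes constants independent of $\gamma$ and $\eta$. Terms $O(1)$ may depend on all the choices made, but not on times or points.

\emph{Step 1. Orbit segments.} Choose ergodic measures $\mu_1,\ldots,\mu_q$ such that the convex hull of the $\Phi(\mu_a)$ is $\eta$-dense in $Q$. By the theorems of Birkhoff and Brin--Katok, there is $\epsilon>0$ with the following property. For all large $L$ there are Borel sets $Z_a$ with $\mu_a(Z_a)\ge1/2$ such that, for $x\in Z_a$,
\begin{gather*}
|S_Lg(x)-L\mu_a(g)|\le\eta L\qquad(g\in\{u_1,\ldots,u_k,f_1,\ldots,f_k\}),\\
\mu_a\{y:d_{I,L}(x,y)<3\epsilon\}\le\tfrac12e^{-L(h_I(\mu_a)-\eta)}\qquad(I\ne\emptyset).
\end{gather*}
Choose $\epsilon'>0$ so that $d(x,y)\le\epsilon'$ implies $d_i(\pi_ix,\pi_iy)<\epsilon$ and $|g(x)-g(y)|\le\eta$ for all these $i$ and $g$. Let $L_0$ be the specification gap for $\epsilon'$. Fix a large $L\ge L_0/\eta$ and put $p=L+L_0$.

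\emph{Step 2. Following the path.} Let $z(t)=\Phi(\gamma_t)$. For $j\ge0$, choose a probability vector $(w^j_a)_a$ such that $\sum_aw^j_a\Phi(\mu_a)$ is within $\eta$ of $(z(jp+p)-z(jp))/p$. Define labels $a_0,a_1,\ldots$ inductively: put
$$D_a(n)=\sum_{j<n}w^j_a-\#\{j<n:a_j=a\},$$
and let $a_n$ maximize $D_a(n)+w_a^n$. The numbers $D_a(n)$ have sum zero and, by induction, exceed $-1$. Hence they are bounded. Let $\tilde z$ be the $Q$-curve with derivative $\Phi(\mu_{a_j})$ on $(jp,jp+p)$. Then the increment of $z-\tilde z$ over any interval of length $t$ has norm at most $\eta t+O(1)$.

Let $\mathbb P$ be the product, on $\Omega=\prod_jZ_{a_j}$, of the normalized restrictions of the $\mu_{a_j}$. For each $\omega\in\Omega$, choose a point $y(\omega)$ given by specification, with precision $\epsilon'$, for the sequence $(\omega_j)$. For $y=y(\omega)$, $g$ as in Step 1, and all $m,n\ge0$,
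\begin{equation}\label{e-follow}
\big|S_ng(T^my)-g\big(z(m+n)-z(m)\big)\big|\le C\eta n+O(1),
\end{equation}
and the same holds with $\tilde z$ in place of $z$. Let $X'$ be the closure of the union of the orbits of the points $y(\omega)$. The last assertion of the proposition follows from \eqref{e-follow}.

\emph{Step 3. The pressure.} Let $r$ be large, let $A\in\cT_{r,\epsilon}$ contain $y=y(\omega)$, and put $\mathbf n=(n_i(y,r))_i$. By \eqref{e-follow}, $|n_i(y,r)-t_i(\gamma,r)|\le C\eta r$. Let $I(j)=\{i:(j+1)p\le n_i(y,r)\}$. If $y(\omega')\in A$, then $d_{I(j),L}(\omega_j,\omega'_j)<3\epsilon$ whenever $I(j)\ne\emptyset$. So the set of these $\omega'$ has outer $\mathbb P$-measure at most
\begin{align*}
\exp\Big(-L\sum_{j:\,I(j)\ne\emptyset}(h_{I(j)}(\mu_{a_j})-\eta)\Big)
&\le\exp\big(-J(\tilde z,\mathbf n)+\Sigma_r\bff(y)+C\eta r\big)\\
&\le\exp\big(-rF(\gamma,r)+\Sigma_r\bff(y)+C\eta r\big).
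\end{align*}
The first inequality uses $p-L\le\eta L$ and \eqref{e-follow}. The second uses \eqref{e-J} and \eqref{e-lip}. Summing over a cover of $X'$ gives $\Lambda^s_{N,\epsilon}(X')\ge1$ for $s=\inf_rF(\gamma,r)-C\eta$ and large $N$.
\end{proof}

In particular, $P^\bu(T,\bff)\ge\Vp$ under specification.

\section{The proof of Theorem \ref{thm-path}: upper bound}\label{s-4}

We begin with a counting lemma which goes back to Bowen \cite{Bo}. The proof is Misiurewicz's argument \cite{Mi}.

\begin{lem}\label{lem-count}
Let $\mu\in\M(X,T)$, $I\ne\emptyset$ and $\epsilon,\eta>0$. There is a weak$^*$ neighborhood $V$ of $\mu$ in the space of probability measures such that, for large $n$, the set $\{x:\frac1n\sum_{j<n}\delta_{T^jx}\in V\}$ is covered by at most $e^{n(h_I(\mu)+\eta)}$ disjoint Borel sets of $d_{I,n}$-diameter less than $\epsilon$.
\end{lem}

\begin{proof}
Pull back from $\prod_{i\in I}X_i$ a finite partition $\alpha$ whose atoms have $d_{I,1}$-diameter less than $\epsilon$ and $\mu$-null boundary. Write $\alpha^n=\bigvee_{j<n}T^{-j}\alpha$. There are $l$ and a convex neighborhood $V$ of $\mu$ such that $H_\theta(\alpha^l)<l(h_I(\mu)+\eta/2)$ for $\theta\in V$.

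Pick one point of the given set in each atom of $\alpha^n$ that meets it, and let $\sigma$ be the uniform measure on these points. Then $\theta=\frac1n\sum_{j<n}\sigma\circ T^{-j}$ lies in $V$. For $n\ge 2l$, the logarithm of the number of points is
$$H_\sigma(\alpha^n)\le\frac nlH_\theta(\alpha^l)+2l\log\#\alpha$$
(see \cite[Lemma 5.3]{FH}). The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-path}: upper bound]
Give the set of all paths the topology of weak$^*$ convergence at each time. For $g\in C(X)$, the functions $t\mapsto\gamma_t(g)$ are uniformly Lipschitz. So this space is compact and metrizable, and $t_i(\gamma,r)$ and $\gamma_{t_i(\gamma,r)}(f_i)$ are continuous in $\gamma$. The invariant paths form a closed subset. For $x\in X$ and $R>0$, define a path by
$$\gamma^{x,R}_t=\frac1R\int_0^{Rt}\delta_{T^{\lfloor\tau\rfloor}x}\,d\tau.$$
Then $n_i(x,Rr)=\lceil Rt_i(\gamma^{x,R},r)\rceil$. Any limit of paths $\gamma^{x_n,R_n}$ with $R_n\to\infty$ is invariant.

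Fix $s>\Vp$ and $\epsilon>0$. Let $\beta$ be a finite Borel partition of $X$ whose atoms have images of diameter less than $\epsilon$ under every $\pi_i$. Given an invariant path $\gamma$, choose $r$ with $F(\gamma,r)<s$, and let $t_i,\tau_j,I_j$ be as in \eqref{e-path}. For $\eta>0$, let $V_j$ be the neighborhood given by Lemma \ref{lem-count} for $I_j$ and the measure $(\gamma_{\tau_j}-\gamma_{\tau_{j-1}})/(\tau_j-\tau_{j-1})$. Put $N_j=\lfloor R\tau_j\rfloor$.

If $\mathcal U$ is a small open neighborhood of $\gamma$ and $R$ is large, then every $x$ in the open set $Z_R=\{x:\gamma^{x,R}\in\mathcal U\}$ satisfies:
\begin{itemize}
\item[(a)] the empirical measure of $(T^nx)_{N_{j-1}\le n<N_j}$ lies in $V_j$, for each $j$;
\item[(b)] $n_i(x,Rr)\le\lfloor Rt_i\rfloor+\eta R$ for each $i$;
\item[(c)] $\Sigma_{Rr}\bff(x)\le R\sum_i\gamma_{t_i}(f_i)+\eta R$.
\end{itemize}
Partition $Z_R$ by recording, for each $j\geq 1$, the set from Lemma \ref{lem-count} which contains $T^{N_{j-1}}x$, and the atoms of $\beta$ which contain $T^nx$ for $N_j\le n<N_j+\eta R$. If $t_i=\tau_j$, then $i\in I_1\cap\cdots\cap I_j$. So by (b), each piece $A$ belongs to $\cT_{Rr,\epsilon}$. By (a) and (c), for large $R$,
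$$\sum_A\exp\Big(-sRr+\sup_A\Sigma_{Rr}\bff\Big)\le\exp\big(Rr(F(\gamma,r)-s)+C\eta R\big),$$
where $C$ does not depend on $\eta$ or $R$. Choose $\eta$, and then $\mathcal U$, so that the right-hand side tends to $0$ as $R\to\infty$.

Finitely many of these neighborhoods cover the invariant paths. For large $R$ their union contains $\gamma^{x,R}$ for every $x$, so the corresponding sets $Z_R$ cover $X$. Hence $\Lambda^s_{N,\epsilon}(X)=0$ for all $N$, and $P^\bu(T,\bff)\le s$.
\end{proof}

\section{The proof of Theorem \ref{thm-main}}\label{s-5}

\subsection{Weights of rank at most two}

\begin{lem}\label{lem-avg}
Let $\gamma$ be an invariant path and $z(t)=\Phi(\gamma_t)$. As $R\to\infty$,
$$\int_1^RF(\gamma,r)\frac{dr}r=\int_1^RG\big(z'(t),\bu(z(t))\big)\,dt+O(1).$$
\end{lem}

\begin{proof}
Put $H(t,r)=r^{-2}g_{\{i:\ u_i(z(t))<r\}}(z'(t))$ for $t,r>0$. By \eqref{e-J}, the left-hand side is the integral of $H$ over $\{1\le r\le R\}$. By the substitution $\tau=1/r$, the integral on the right is that of $H$ over $\{1\le t\le R\}$. Now $H=O(r^{-2})$, and $H$ vanishes unless $t\le Cr$. So for each $c>0$, the integrals of $|H|$ over $\{t\le c\le r\}$ and $\{r\le c\le t\}$ are bounded independently of $c$. These sets, for $c=1$ and $c=R$, cover the symmetric difference of the two regions.
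\end{proof}

\begin{pro}\label{pro-rank2}
If $\bu$ has rank at most two, then $\Vp=\Vi$.
\end{pro}

\begin{proof}
Let $s=\Vi$. Choose $u,v\in\{u_1,\ldots,u_k\}$, possibly equal, such that $\bu(z)$ is a linear function of $(u(z),v(z))$ on $Q$. Let $\Xi$ be the compact interval of values of $\log(v/u)$ on $Q$. There is a continuous map $\bw:\Xi\to(0,\infty)^k$ with
$$\bu(z)=u(z)\,\bw\big(\log(v(z)/u(z))\big)\qquad(z\in Q).$$
For $\xi\in\Xi$, consider the linear functionals
$$A_\xi(z)=G(z,\bw(\xi))-su(z),\qquad B_\xi(z)=e^{-\xi}v(z)-u(z).$$
If $z\in Q$ and $B_\xi(z)=0$, then $A_\xi(z)=u(z)(G(z,\bu(z))-s)\le0$ by \eqref{e-Vi}. The minimax theorem therefore gives
$$\inf_{\lambda\in\R}\max_{Q}(A_\xi-\lambda B_\xi)=\max_{Q}\inf_{\lambda\in\R}(A_\xi-\lambda B_\xi)\le0.$$
Fix $\eta>0$. The condition $\max_Q(A_\xi-\lambda B_\xi)<\eta$ is open in $\xi$ and convex in $\lambda$. A partition of unity thus yields a continuous function $\lambda:\Xi\to\R$ such that
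\begin{equation}\label{e-mult}
A_\xi(z)\le\lambda(\xi)B_\xi(z)+\eta\qquad(\xi\in\Xi,\ z\in Q).
\end{equation}

Let $\gamma$ be an invariant path. Put $z(t)=\Phi(\gamma_t)$, $U(t)=u(z(t))$ and $\xi(t)=\log(v(z(t))/U(t))$. Since $z(t)/t\in Q$, we have $\xi(t)\in\Xi$ and $\bu(z(t))=U(t)\bw(\xi(t))$. Moreover $\xi'=B_\xi(z')/U$ almost everywhere. Apply \eqref{e-mult} to $z'(t)$ and divide by $U(t)$:
$$G(z',\bu(z))\le s\frac{U'}U+\lambda(\xi)\xi'+\frac\eta U.$$
The integral of the middle term over $[1,R]$ is $\int_{\xi(1)}^{\xi(R)}\lambda$, which is bounded in $R$. As $U(t)\asymp t$, Lemma \ref{lem-avg} gives
$$\inf_rF(\gamma,r)\log R\le(s+C\eta)\log R+O(1),$$
with $C$ independent of $\eta$. Let $R\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}(i),(ii)]
Theorem \ref{thm-path} and Proposition \ref{pro-rank2} give $\Ve\le P^\bu(T,\bff)\le\Vi$.

In rank one, $\bu(z)=u_1(z)\bw$ on $Q$ for a fixed $\bw$. The linear inequality $G(z,\bw)\le\Ve\,u_1(z)$ holds on $\Phi(\E(X,T))$, hence on $Q$. So $\Vi\le\Ve$.

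Now assume rank two and specification. Let $\mu\in\M(X,T)$, and take $X'$ from Proposition \ref{pro-spec} for the path $t\mu$. The pressure on $X'$ is that of the subsystem $(X',T)$, on which $\bu$ has rank at most two. So some $\nu\in\M(X',T)$ has $F(\nu)\ge F(\mu)-C\eta$. On $\M(X',T)$, the function $F$ differs by at most $C\eta$ from $G(\Phi(\cdot),(\mu(u_i))_i)$, which is linear in $\Phi$. Hence some ergodic component $\nu'$ of $\nu$ has $F(\nu')\ge F(\mu)-C'\eta$. Letting $\eta\to0$ gives $\Ve\ge\Vi$.
\end{proof}

\subsection{Weights of rank at least three}

\begin{proof}[Proof of Theorem \ref{thm-main}(iii)]
After relabelling, there are $m_1,m_2,m_3\in\M(X,T)$ such that the vectors $e_a=(m_a(u_i))_{i=1}^3$ form a basis of $\R^3$. Choose $(\chi_1,\chi_2,\chi_3)$ in the open cone generated by the $e_a$, with every $\log\chi_i$ rational. Choose $\omega\ge2$ with $\omega\log\chi_i\in2\pi\Z$ for $i=1,2,3$. Reading these three indices cyclically, put
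$$f_i=-b\,\frac{\chi_i}{\chi_{i+1}}\,u_{i+1}\qquad(i=1,2,3),$$
where $b>0$, and let the remaining $f_i$ vanish. By the inequality of arithmetic and geometric means, $\sum_i\mu(f_i)/\mu(u_i)\le-3b$ for every $\mu$. Since the entropy is finite,
\begin{equation}\label{e-stat}
\Vi\le-3b+C,
\end{equation}
with $C$ independent of $b$.

Let $\xi_i(\sigma)=\cos(\omega\sigma-2\pi i/3)$ and $U_i(\tau)=\chi_i\tau\exp(\kappa\xi_i(\log\tau))$ for $\tau>0$. If $\kappa>0$ is small, then $(U_i'(\tau))_i$ stays close to $(\chi_i)_i$. Hence $(U_i(\tau))_i=\sum_ac_a(\tau)e_a$, where $c_a(0+)=0$ and $c'_a$ lies between two positive constants. Reparametrizing $\sum_ac_a(\tau)m_a$ by its total mass, we get an invariant path $\gamma$.

Fix $r=e^\rho$, and define $\sigma_i$ by $U_i(e^{\sigma_i})=r$, that is, $\sigma_i=\rho-\log\chi_i-\kappa\xi_i(\sigma_i)$. With $\Delta_i=\xi_{i+1}-\xi_i$, we have $\gamma_{t_i}(f_i)/r=-b\exp(\kappa\Delta_i(\sigma_i))$. Since $\log\chi_i$ is a period of each $\xi_j$,
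$$\Delta_i(\sigma_i)=\Delta_i(\rho)-\kappa\xi_i(\rho)\Delta'_i(\rho)+O(\kappa^2).$$
Now $\sum_i\Delta_i=0$, $\sum_i\Delta_i^2=9/2$ and $\sum_i\xi_i\Delta'_i=3\sqrt3\,\omega/4$ identically. So, uniformly in $r$,
$$\sum_{i=1}^3\exp(\kappa\Delta_i(\sigma_i))=3-\tfrac34(\sqrt3\,\omega-3)\kappa^2+O(\kappa^3).$$
Fix $\kappa$ so small that this is at most $3-c$ for some $c>0$. The entropy terms in \eqref{e-path} are non-negative, so Theorem \ref{thm-path} gives $P^\bu(T,\bff)\ge-3b+cb$. For large $b$ this exceeds the bound \eqref{e-stat}.
\end{proof}

\section{Dominated expanding sets on surfaces}\label{s-6}

In this section we prove Theorem \ref{thm-dom}. Write $D=\dim_DK$ and
$$d_n(y,z)=\max_{0\le j\le n}d(T^jy,T^jz),\quad a_n(x)=\|(D_xT^n)^{-1}\|,\quad b_n(x)=\|D_xT^n\|^{-1}.$$
There are $\lambda>1$ and $\epsilon_0>0$ such that $e^{-Cn}\le b_n\le a_n\le\lambda^{-n}$ on $K$, and $d(Ty,Tz)\ge\lambda d(y,z)$ for $y,z\in K$ with $d(y,z)\le\epsilon_0$. Measures are regarded as outer measures.

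\subsection{Strips}
Strict invariance of a cone field is an open condition, so we may assume that $\cC_x$ is defined and smooth near $K$. Take $\epsilon_0$ small. For $y,z\in K$, put
$$\Delta(y,z)=\min\{\dist(\exp_y^{-1}z,\cC_y),\ 2\epsilon_0-d(y,z)\}$$
if $d(y,z)\le2\epsilon_0$, and $\Delta(y,z)=0$ otherwise. Then $\Delta$ is Lipschitz and $\Delta\le d$. When $d(y,z)\le\epsilon_0$, the minimum equals its first term.

A \emph{$\delta$-strip} is a set $S\subseteq K$ with $\Delta\le\delta$ on $S\times S$. Strips replace the preimages of balls in the missing factor. A set of diameter at most $\delta$ is a $\delta$-strip, and the $\rho$-neighborhood in $K$ of a $\delta$-strip is a $(\delta+C\rho)$-strip.

\begin{lem}\label{lem-geo}
If $\epsilon_0$ is small enough, there is a non-decreasing sequence $\Theta_n=e^{o(n)}$ with the following property. Let $x,y,z\in K$ satisfy $d_n(x,y),d_n(x,z)\le\epsilon_0/2$, and let $a=a_n(x)$, $b=b_n(x)$. Then
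\begin{itemize}
\item[(a)] $a_n(y)/a$ and $b_n(y)/b$ lie in $[\Theta_n^{-1},\Theta_n]$;
\item[(b)] $d(y,z)\le\Theta_na$ and $d(T^ny,T^nz)\le\Theta_nd(y,z)/b$;
\item[(c)] $\Delta(T^ny,T^nz)\le\Theta_n\Delta(y,z)/a$;
\item[(d)] $d(y,z)\le\Theta_n(b+\Delta(y,z))$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume $n\ge1$. Let $x_j,y_j,z_j$ be the $j$-th iterates. Their mutual distances are at most $\epsilon_0\lambda^{j-n}$. Put $v_j=\exp_{y_j}^{-1}z_j$. Since $T$ is $C^1$, we have $v_{j+1}=D_{y_j}Tv_j+o(|v_j|)$ uniformly. So $v_{j+1}=A_jv_j$ for a linear map $A_j$ whose distance from $D_{y_j}T$ tends to $0$ with $|v_j|$.

In each tangent plane, take as basis the unit vectors on the edges of one half of the cone. Choose the halves consistently along the orbit and at nearby points. In these bases, the entries and the absolute determinants of $D_{x_j}T$, $D_{y_j}T$ and $A_j$ lie in a fixed interval $[C^{-1},C]$. The three matrices differ by at most $\omega_{n-j}$, where $(\omega_m)$ is a fixed null sequence. By positivity, the entries and the determinants of $D_xT^n$, $D_yT^n$ and $A=A_{n-1}\cdots A_0$ agree up to the factor $\prod_{m\le n}(1+C\omega_m)=e^{o(n)}$. The singular values of $A$ are $\|A\|$ and $|\det A|/\|A\|$. This proves (a) and (b).

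The four entries of $A$ are uniformly comparable, because this is true of its first and last factors. Hence $|Ac|\asymp\|A\||c|$ for $c\in\cC_y$. Let $e$ be a unit vector parallel to $A^{-1}(1,-1)$. Its coordinates have opposite signs and comparable sizes, so its angle with $\cC_y$ is bounded below. Also $|Ae|\asymp|\det A|/\|A\|$. Using the line in $\cC_y$ nearest to $v_0$, write $v_0=c+te$ with $c\in\cC_y$ and $|t|\le C\Delta(y,z)$. Then $v_n=Ac+tAe$ with $Ac\in\cC_{y_n}$, which gives (c). Finally $|c|\le C(\epsilon_0+|t||Ae|)/\|A\|$, which gives (d).
\end{proof}

\subsection{From separated sets to ergodic measures}
Put $\epsilon=\epsilon_0/10$. We call $E\subseteq K$ \emph{$n$-separated} if $d_n(x,x')>3\epsilon$ for distinct $x,x'\in E$. In the next proof an estimate for strips at one scale is iterated, in the spirit of the lower bounds for projections in \cite{HS}.

\begin{lem}\label{lem-close}
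Fix $\beta\ge0$ and a sequence $R_n=e^{o(n)}$. Let $E$ be an $n$-separated set of $N$ points, let $x_0\in E$, and put $a=a_n(x_0)$, $b=b_n(x_0)$. Suppose that $a_n/a$ and $b_n/b$ take values in $[e^{-1},e]$ on $E$, and that
\begin{equation}\label{e-nonconc}
\#(E\cap S)\le R_nN\delta^\beta\quad\text{for every $\delta$-strip $S$ with }\delta\ge a.
\end{equation}
Then $Na^\beta\le e^{o(n)}b^{\beta-D}$, uniformly in $E$.
\end{lem}

\begin{proof}
Let $L_0$ be the specification gap for $\epsilon$, and let $p=n+L_0$. Let $Y$ be the set of $y\in K$ for which there is $\omega\in E^\N$ with $d_n(T^{jp}y,\omega_j)\le\epsilon$ for all $j\geq 0$. This sequence $\omega=\iota(y)$ is unique. The set $Y$ is compact, and by specification $\iota$ is a factor map from $(Y,T^p)$ onto the full shift $E^\N$. Lift the uniform Bernoulli measure $\mathbb P$ to a $T^p$-ergodic measure $m$ on $Y$. The measure $\frac1p\sum_{j<p}m\circ T^{-j}$ is $T$-ergodic and dominates $m/p$. So $\dim_Hm\le D$.

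Below, $\Theta=e^{o(n)}$ is sufficiently large and independent of $E$. By Lemma \ref{lem-geo}(a), $a_p=e^{o(n)}a$ and $b_p=e^{o(n)}b$ on $Y$. So for $y,z\in Y$ with $d_p(y,z)\le2\epsilon$,
\begin{equation}\label{e-step}
d(T^py,T^pz)\le\Theta\, d(y,z)/b,\qquad\Delta(T^py,T^pz)\le\Theta\,\Delta(y,z)/a.
\end{equation}

Let $\psi(\delta)$ be the supremum of $\mathbb P(\iota S)$ over $\delta$-strips $S\subseteq Y$. Consider such a strip with $\delta\le a$. By Lemma \ref{lem-geo}(b), the first letters of its points lie within $e\Theta_na$ of $S$. By \eqref{e-nonconc}, there are at most $e^{o(n)}Na^\beta$ of these letters. Split $S$ according to the first letter of $y$, and according to the position of $T^ny$ in a fixed finite partition of $K$ into sets of $d_{L_0}$-diameter at most $\epsilon$. This gives at most $\Theta Na^\beta$ pieces $S'$, each of $d_p$-diameter at most $2\epsilon$. By \eqref{e-step},
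$$\mathbb P(\iota S')\le N^{-1}\mathbb P(\iota T^pS')\le N^{-1}\psi(\Theta\delta/a).$$
Hence $\psi(\delta)\le\Theta a^\beta\psi(\Theta\delta/a)$. Since $\psi\le1$, iteration gives
\begin{equation}\label{e-psi}
\psi\big((a/\Theta)^l\big)\le(\Theta a^\beta)^l\qquad(l\ge0).
\end{equation}

Next, let $y,z\in Y$ with $d(y,z)\le b/\Theta$. Then $d_p(y,z)\le\epsilon$. Otherwise, Lemma \ref{lem-geo}(b), applied just before the first time at which the distance exceeds $\epsilon$, would give $\epsilon\le C\Theta_pd(y,z)/b_p(y)$, which is false for large $\Theta$. In particular $y$ and $z$ have the same first letter.

Now let $V\subseteq Y$ have diameter at most $(b/\Theta)^j$. By induction and \eqref{e-step}, the first $j$ letters are constant on $V$, and $T^{jp}V$ is a $(b/a)^j$-strip. Apply \eqref{e-psi} with $l=\lfloor j\log(a/b)/\log(\Theta/a)\rfloor\le Cj$. We get
$$m(V)\le\mathbb P(\iota V)\le N^{-j}\psi\big((b/a)^j\big)\le(\Theta/a)^\beta\big(\Theta^{C'}N^{-1}(b/a)^\beta\big)^j,$$
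where $C'=(1+\beta)C$. The mass distribution principle now yields
$$D\ge\dim_Hm\ge\frac{\log\big(\Theta^{-C'}N(a/b)^\beta\big)}{\log(\Theta/b)},$$
which is the assertion.
\end{proof}

\subsection{A self-improving estimate}

\begin{lem}\label{lem-boot}
Let $s>D$ and $\beta\ge0$. Let $\nu\ne0$ be a finite Borel measure on $K$ such that $\nu(V)\le C(\diam V)^s$ for all $V\subseteq K$, and $\nu(S)\le C\delta^\beta$ for all $\delta>0$ and all $\delta$-strips $S$. Then some non-zero restriction of $\nu$ satisfies the same hypotheses with $\beta+(s-D)/2$ in place of $\beta$, and with another constant.
\end{lem}

\begin{proof}
For each $n$, take a maximal $n$-separated set $E_n$, and a Borel partition of $K$ into cells $W_{n,x}\subseteq\{y:d_n(x,y)\le3\epsilon\}$, $x\in E_n$. We call $x$ the center of $W_{n,x}$. Note that $\#E_n\le e^{Cn}$. Discard the cells of mass less than $e^{-n}/\#E_n$. Sort the others into $O(n^3)$ classes according to the integer parts of $\log a_n(x)$, $\log b_n(x)$ and $\log\nu(W_{n,x})$. Discard the classes of total mass less than $n^{-5}$. The mass discarded at level $n$ is $O(n^{-2})$. So for some $n_0$, the set $Z$ of points which are not discarded at any level $n\ge n_0$ has positive measure.

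Consider a retained class of level $n$, with $N$ cells and set of centers $E$. Let $a\ge b$ be the values of $a_n$ and $b_n$ at one center. Each cell has mass at least $(en^5N)^{-1}$ and lies within $e\Theta_na$ of its center. If $\delta\ge a$, the cells with centers in a given $\delta$-strip therefore lie in a $C\Theta_n\delta$-strip. So the hypothesis on $\nu$ implies \eqref{e-nonconc} with $R_n=Cn^5\Theta_n^\beta$. By Lemma \ref{lem-close},
\begin{equation}\label{e-class}
Na^\beta\le e^{o(n)}b^{\beta-D}.
\end{equation}

Let $S$ be a $\delta$-strip with $\delta$ small. For $y\in S\cap Z$, let $n$ be the least integer with $b_n(y)\le\delta$. Then $b_n(y)\asymp\delta$ and $n\asymp\log(1/\delta)$. By Lemma \ref{lem-geo}(a), the level $n$ cell of $y$ belongs to a retained class with $b=\delta^{1+o(1)}$. Altogether $O(\log^4(1/\delta))$ classes arise in this way.

Fix one of them. The centers of its cells which meet $S$ lie in a strip of width $\delta+C\Theta_na\le\delta^{-o(1)}a$. By \eqref{e-nonconc} and \eqref{e-class}, there are at most $\delta^{\beta-D-o(1)}$ such cells. By Lemma \ref{lem-geo}(d), each meets $S$ in a set of diameter at most $\delta^{1-o(1)}$, whose mass is at most $\delta^{s-o(1)}$. Summing, we obtain $\nu(S\cap Z)\le\delta^{\beta+s-D-o(1)}$, uniformly in $S$. So $\nu|_Z$ has the required properties.
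\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dom}]
Clearly $D\le\dim_HK$. Suppose that $D<s<\dim_HK$. Frostman's lemma gives a measure satisfying the hypotheses of Lemma \ref{lem-boot} with $\beta=0$. After finitely many applications of that lemma, we reach a non-zero measure with $\beta>2$. This is impossible, since $K$ is covered by $O(\delta^{-2})$ sets of diameter $\delta$, each of which is a $\delta$-strip.
\end{proof}

\section{A planar repeller with a dimension gap}\label{s-7}

In this section we prove Theorem \ref{thm-gap}. Put
$$m=\ell+1,\quad A=60m^3,\quad U=10A,\quad W=AU,\quad N=2^{4W},\quad\theta=(16N)^{-2}.$$

\subsection{The construction}
Let $\sigma$ be the shift on $\Sigma=\{1,\ldots,2N\}^\N$, and write $\omega|n=\omega_0\cdots\omega_{n-1}$. For a letter $i$, put $\bar i=\max\{i-N,0\}$, and call $i$ \emph{marked} if $\bar i>0$. Let $u(i)=U$ for all $i$. Let $v(i)=W$ if $i$ is marked, and $v(i)=1$ otherwise. Extend $u$ and $v$ additively to words, and define
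\begin{align*}
p(w)&=\min\{v(w^0)+m\,u(w^1)+m^2v(w^2)+m^3u(w^3)+\cdots\},\\
q(w)&=\min\{u(w^0)+m\,v(w^1)+m^2u(w^2)+m^3v(w^3)+\cdots\}.
\end{align*}
The minima are over all factorizations $w=w^0w^1\cdots$ into finitely many words, which may be empty. The integers $p(w)$ and $q(w)$ depend only on the barred word $\bar w$. Each increases by at least $1$ when a letter is appended to $w$. Distinguishing whether $w^0$ is empty, we find
\begin{equation}\label{e-rec}
\begin{aligned}
p(iw)&=\min\{v(i)+p(w),\ m\,q(iw)\},\\
q(iw)&=\min\{U+q(w),\ m\,p(iw)\}.
\end{aligned}
\end{equation}

Define $\Pi:\Sigma\to\R^2$ by
$$\Pi\omega=\Big(\sum_{n\ge0}\bar\omega_n\theta^{p(\omega|n)},\ \ \sum_{n\ge0}\bar\omega_n\theta^{q(\omega|n)}+\sum_{n\ge0}\omega_n\theta^{Un+1/2}\Big),$$
and let $K=\Pi\Sigma$. For $\omega\ne\omega'$, let $n$ be the first index at which they differ, and let $\bar n\in[n,\infty]$ be the first index at which $\bar\omega$ and $\bar\omega'$ differ. The three series change by
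$$\theta^{p(\omega|\bar n)},\qquad\theta^{q(\omega|\bar n)},\qquad\theta^{Un+1/2}$$
respectively, up to factors of absolute value in $[1/2,4N]$. The first two quantities are read as $0$ if $\bar n=\infty$. The last two exponents differ by at least $1/2$, so one of the last two changes is at least twice the other in absolute value. Therefore
\begin{equation}\label{e-dist}
|\Pi\omega-\Pi\omega'|\asymp\theta^{\min\{Un,\ p(\omega|\bar n),\ q(\omega|\bar n)\}}.
\end{equation}
In particular $\Pi$ is a homeomorphism onto $K$. Define $T=\Pi\sigma\Pi^{-1}$ on $K$.

\begin{lem}
The map $T$ extends to a $C^\ell$ map of $\R^2$ for which $K$ is a repeller.
\end{lem}

\begin{proof}
Let $K_i=\Pi\{\omega:\omega_0=i\}$ and $L_i=\operatorname{diag}(\theta^{v(i)},\theta^U)$. If $\omega_0=i$, then by \eqref{e-rec},
$$\Pi\omega-L_i\Pi\sigma\omega=c_i+\sum_{n\ge1}\bar\omega_n(\alpha_n,\beta_n).$$
Here $c_i$ is a constant vector, the numbers $\alpha_n,\beta_n$ depend only on $\bar\omega|n$, and
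$$0\le\alpha_n\le\theta^{mq(\omega|n)},\qquad0\le\beta_n\le\theta^{mp(\omega|n)}.$$
For two sequences starting with $i$, the terms of index less than $\bar n$ coincide. By \eqref{e-dist}, the remaining terms contribute $O(|\Pi\omega-\Pi\omega'|^m)$. Thus $\rho_i(z)=Tz-L_i^{-1}z$ satisfies
$$|\rho_i(z)-\rho_i(z')|\le C|z-z'|^{\ell+1}\qquad(z,z'\in K_i).$$
By Whitney's extension theorem \cite{Wh}, $\rho_i$ extends to a $C^\ell$ map whose derivatives of orders $1,\ldots,\ell$ vanish on $K_i$. The compact sets $K_i$ are disjoint. So $T$ extends to a $C^\ell$ map with $DT=L_i^{-1}$ on $K_i$, and $K$ is expanding.

As $T:K_i\to K$ is bijective, $T$ maps a neighborhood of $K_i$ diffeomorphically onto a neighborhood of $K$, and the inverse is locally contracting. Hence $\dist(Tz,K)\ge2\dist(z,K)$ for $z$ near $K$. So $K$ is a repeller.
\end{proof}

\subsection{The dimension estimates}
Theorem \ref{thm-gap} follows from the next two lemmas. Put $d_0=\log N/\log(1/\theta)$.

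\begin{lem}
$\dim_DK\le d_0(1/U+1.5/W)$.
\end{lem}

\begin{proof}
Let $\mu$ be ergodic on $\Sigma$, and let $\varrho$ be the frequency of marked letters. Put $\chi=1-\varrho+W\varrho$ and $\chi'=\min\{\chi,U\}$. Up to a null set, $\Sigma$ is a countable union of sets $Z$ on each of which the frequency converges uniformly. It suffices to bound the upper box dimension of $\Pi Z$.

For $\omega\in Z$, every subword $w'$ of $\omega|n$ has $v(w')\ge\chi|w'|-o(n)$. In a factorization of $\omega|n$, a factor $w^j$ with $m^j\ge U$ contributes at least $\chi'|w^j|$ to the sums defining $p$ and $q$. Each of the boundedly many other factors contributes at least $\chi'|w^j|-o(n)$. Thus
$$\min\{p(\omega|n),q(\omega|n)\}\ge\chi'n-o(n).$$
By \eqref{e-dist}, $\Pi\omega$ is determined up to $O(\theta^R)$ by $\omega|\lceil R/U\rceil$ together with $\bar\omega|n$, for some $n=R/\chi'+o(R)$.

If $\chi\ge U$, there are at most $(2N)^{R/U+o(R)}$ possibilities. If $\chi<U$, there are at most $(2N)^{R/U}2^nN^{\varrho n+o(R)}$. In the latter case $n\le R+o(R)$ and $\varrho n\le R/W+o(R)$. In both cases,
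$$\log(1/\theta)\,\overline{\dim}_B\Pi Z\le(1/U+1/W)\log N+2\log2.$$
Finally $2\log2=(\log N)/(2W)$.
\end{proof}

\begin{lem}
$\dim_HK\ge d_0(1/U+1.6/W)$.
\end{lem}

\begin{proof}
Let $J_j=\Z\cap[2^j,2^j(1+1/U))$, $J=\bigcup_{j\geq 0}J_j$ and $c(t)=\#(J\cap[0,t))$. Then
$$c(2^j)=2^j/U+O(j),\qquad c(t)\le2t/U+O(\log t).$$
Let $\nu$ be the product measure on $\Sigma$ under which $\omega_n$ is uniform among the $N$ marked letters if $n\in J$, and uniform among the $N$ unmarked letters otherwise.

Let $\omega\in\operatorname{supp}\nu$, and let $w$ be its prefix ending at the last position of $J_{j+1}$. Cut $w$ into four words: before $J_j$, after $J_j$, and before $J_{j+1}$. This factorization gives
$$p(w)\le(1+A)2^j+m2^j+m^22^j+m^32^{j+1}+O(j)<1.1A\,2^j$$
for large $j$, because $1+m+m^2+2m^3\le A/12$.

Given a large $R$, choose $j$ with $1.1A\,2^j\le R<2.2A\,2^j$. Suppose that $\omega,\omega'\in\operatorname{supp}\nu$ and $|\Pi\omega-\Pi\omega'|\le c_0\theta^R$, where $c_0$ is a small constant. By \eqref{e-dist}, the two sequences agree at all positions below $R/U$, and their barred sequences agree up to the end of $J_{j+1}$. A marked letter $i$ is determined by $\bar i$, so they also agree on $J\cap[0,2^{j+2})$. Since $U^2=10W$, the number of these positions is at least
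$$\frac RU+c(2^{j+2})-c(R/U)\ge\frac RU+\Big(\frac4{2.2}-\frac2{10}\Big)\frac RW-O(\log R)\ge\frac RU+\frac{1.6R}W.$$
Each position contributes a factor $1/N$ to $\nu$. The lemma follows from the mass distribution principle.
\end{proof}

\section{Final remarks and examples}\label{s-8}

\subsection{}\label{s-GL}
Consider a Gatzouras--Lalley carpet, and suppose for simplicity that its rectangles, and also its columns, are pairwise disjoint. Let $X$ be the full shift on the rectangles, $\pi_1$ the identity, and $\pi_2$ the map which records columns. Let $e^{-u_1}$ and $e^{-u_2}$ be the height and the width of the first rectangle. The $\bu$-weighted Bowen balls of order $r$ correspond, up to bounded factors, to Euclidean balls of radius $e^{-r}$. So $P^\bu(T,0)$ is the Hausdorff dimension of the carpet. By Theorem \ref{thm-main}, it equals the supremum of \eqref{e-GL}. That expression does not decrease when $\mu$ is replaced by the Bernoulli measure with the same one-letter distribution. We thus recover the formula of \cite{LG}.

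\subsection{}
The following example shows the role of specification in Theorems \ref{thm-main}(ii) and \ref{thm-dom}.

\begin{ex}\label{ex}
Take the carpet generated by the two maps $(x/4+3l/8,\,y/8)$, $l=0,1$, which we call of type $\mathsf a$, and the four maps $(x/4+3/4,\,y/16+l/4)$, $0\le l\le3$, of type $\mathsf b$. Their inverses define a piecewise affine map for which the carpet is expanding and dominated. Let $X$ be the one-sided subshift in which a word is allowed if its sequence of types occurs in
$$\cdots\mathsf a\,\mathsf a\,\mathsf a\,\mathsf b\,\mathsf a^2\mathsf b^2\mathsf a^3\mathsf b^3\cdots.$$
Let $K$ be the corresponding compact invariant subset of the carpet.

An allowed word of length $n$ changes type $O(\sqrt n)$ times. So every ergodic measure is carried by one of the full shifts $X_{\mathsf a}$, $X_{\mathsf b}$ on the letters of one type. These code self-similar subsets of lines, of dimensions $\log2/\log4$ and $\log4/\log16$. Hence $\dim_DK=1/2$.

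Now choose letters independently and uniformly, with types $\mathsf a\mathsf b\mathsf a^2\mathsf b^2\cdots$. Cylinders of length $n$ have width $4^{-n}$ and height $2^{-7n/2+o(n)}$. Suppose that two such sequences code points at distance at most $2^{-R}$. Then they agree at the positions of type $\mathsf a$ below $R/2-o(R)$, and at the positions of type $\mathsf b$ below $2R/7-o(R)$. So sets of diameter $2^{-R}$ have measure at most $2^{-R/4}4^{-R/7}2^{o(R)}$, and
$$\dim_HK\ge\frac14+\frac27=\frac{15}{28}>\frac12=\dim_DK.$$

With the factors and weights of Section \ref{s-GL} and $\bff=0$, this says that $\Ve=1/2<P^\bu(T,0)$ on $X$. The subsystem $X_{\mathsf a}\cup X_{\mathsf b}$ has the same invariant measures as $X$, so it has $\Vi\ge15/28$. Its pressure, however, is $1/2$.
\end{ex}

\subsection{}
In rank two, $\Vi$ nevertheless has a topological meaning for every TDS. Let $P_N$ be the pressure of the Cartesian power $X^N$ with the product factor maps, the weights $\sum_{l=1}^Nu_i(x_l)$ and the potentials $\sum_{l=1}^Nf_i(x_l)$.

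\begin{pro}\label{pro-power}
If $\bu$ has rank at most two, then $\sup_NP_N=\Vi$.
\end{pro}

\begin{proof}
As in Section \ref{s-2}, we may assume that the $h_I$ are bounded. The weights on $X^N$ have the same rank as $\bu$. Let $\nu$ be invariant on $X^N$, and let $\bar\nu$ be the average of its marginals. Then $h_I(\nu)\le Nh_I(\bar\nu)$, so $F(\nu)\le F(\bar\nu)$, with equality if $\nu$ is a product. By Theorem \ref{thm-main}, $P_N\le\Vi$.

Conversely, let $\nu$ be a product of $N$ ergodic measures. Almost all its ergodic components have the same marginals as $\nu$. By Jacobs' theorem one of them, $\nu'$, has $F(\nu')\ge F(\nu)$. So $P_N\ge F(\bar\nu)$. As $N$ and $\nu$ vary, the vectors $\Phi(\bar\nu)$ are dense in $Q$. Now apply \eqref{e-Vi}.
\end{proof}

\subsection{}
We close with two questions which our methods leave open. Is the supremum defining $\dim_DK$ attained in Theorem \ref{thm-dom}? And is there a $C^\infty$ repeller on a surface with $\dim_HK>\dim_DK$? The construction of Section \ref{s-7} gives only finite smoothness, since the ratios of its expansion exponents grow with $\ell$.

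\end{document}
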